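\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{stheorem}{Theorem}[section]
\newtheorem{sclaim}[stheorem]{Claim}
\newtheorem{scorollary}[stheorem]{Corollary}
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{sremarks}[stheorem]{Remarks}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cV{\mathcal V}
\def\gG{\mathfrak G}\def\gX{\mathfrak X}\def\gZ{\mathfrak Z}
\def\ZZ{\mathbb Z}\def\an{\mathrm{an}}\def\Mer{\mathrm{Mer}}

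\title[Twisted flag varieties in bad characteristic]{Twisted flag varieties over semiglobal fields of bad residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local-global principle for all twisted flag varieties over a semiglobal field of residue characteristic different from $2$ and $3$. In residue characteristics $2$ and $3$ we prove it outside an explicit list of varieties of exceptional type. The residue field may be imperfect.
\end{abstract}

\maketitle

\section{Introduction}

We fix a complete discrete valuation ring $T$, with uniformizer $t$, fraction field $K$ and residue field $k$ of characteristic $p\geq 0$. Let $F$ be a function field in one variable over $K$, let $G$ be a reductive $F$--group and let $Z$ be a twisted flag variety of $G$. We call $Z$ \emph{locally soluble} if $Z(F_v)\neq\emptyset$ for every discrete valuation $v$ coming from a regular projective $T$--model of $F$.

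Gille and Parimala \cite[Th. 1.1]{GP} showed that a locally soluble $Z$ has an $F$--point, provided $p$ does not divide the order of the automorphism group of the absolute root system of $G$. This excludes all $p\leq n+1$ in type $A_n$ and all $p\leq 7$ in type $E_8$. Our aim is to remove this assumption. Nothing is assumed on $k$; in particular it need not be perfect.

\begin{stheorem}\label{thm_main}
Assume that $Z$ is locally soluble. Then $Z(F)\neq\emptyset$ in each of the following cases.

\smallskip
(a) $p\neq 2,3$.

(b) $G$ has no factor of type $^{3}D_4$, $^{6}D_4$, $E_6$, $E_7$ or $E_8$.

(c) $Z$ is the variety of Borel subgroups of $G$.

(d) For every $v$, the group $G_{ad}$ splits over a tamely ramified extension of $F_v$.
\end{stheorem}

Case (d) already contains the theorem of Gille and Parimala. Cases (a), (b) and (c) follow from a more precise statement. We write $\Par_I(G)$ for the variety of parabolic subgroups whose Levi subgroups have $I$ as set of simple roots, in Bourbaki's numbering.

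\begin{stheorem}\label{thm_list}
Let $G$ be absolutely simple and let $Z=\Par_I(G)$ be locally soluble. Then $Z(F)\neq\emptyset$, except possibly when $I$ is a proper subset of the Dynkin diagram containing one of the sets below.
\[
\begin{array}{c|c|c}
\text{type of } G & p=2 & p=3\\ \hline
{}^{3}D_4,\ {}^{6}D_4 & \{1,3,4\} & \{1,3,4\}\\
{}^1E_6 & \text{none} & \{1,3,5,6\}\\
{}^2E_6 & \{3,4,5\},\ \{1,3,5,6\} & \{1,3,5,6\}\\
E_7 & \{2,5,7\},\ \{2,3,4,5\} & \{1,2,3,4,5,6\}\\
E_8 & \{2,3,4,5\} & \{1,2,3,4,5,6\}
\end{array}
\]
\end{stheorem}

For instance, among the $255$ types of proper parabolic subgroups of $E_8$, we cover all for $p=5$, $252$ for $p=3$, and $240$ for $p=2$. The statement one would like has no exceptions at all. We have neither a proof nor a counterexample for the cases in the table.

The principle was conjectured for $p$--adic $K$ by Colliot-Th\'el\`ene, Parimala and Suresh, who proved it for quadrics when $p\neq2$ \cite{CTPS}. Other classical cases were obtained, under restrictions on $p$, in \cite{RS,Wu,PS,Gu}; see \cite{BGG} for a refinement on quadrics and \cite{BrS} for good reduction. Patching gives principles in all characteristics, but with respect to more overfields \cite{HHK,Me,GP}. The difficulty is to pass to discrete valuations, see \cite{HHKP,Me2}.

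\smallskip

The paper is organized as follows. Section 2 proves (d) by extending $G$ equivariantly to a Kummer cover of a two-dimensional local ring. Section 3 provides rational points of controlled height on anisotropic classical groups. In section 4 we use them to run a Euclidean algorithm on the Berkovich curve, which settles the classical groups however wild their ramification. Section 5 deals with the exceptional groups.

\medskip

\noindent{\bf Conventions and notation.}
$(a)$ We denote by $X$ the regular projective $K$--curve of $F$. A \emph{model} is a regular projective $T$--model of $F$. The valuations given by codimension one points of models are called \emph{divisorial}. They are the valuations of the closed points of $X$, together with the residually transcendental extensions of the valuation of $K$. So local solubility persists over finite extensions of $F$.

\smallskip

\noindent $(b)$ We write $\Delta_0(G)$ for the type of a minimal parabolic subgroup, that is, for the diagram of the anisotropic kernel. For a field $E\supset F$, we have $\Par_I(G)(E)\neq\emptyset$ if and only if $\Delta_0(G_E)\subset I$. An absolutely simple group is \emph{classical} if it has type $A$, $B$, $C$ or $D$ and is not trialitarian.

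\smallskip

\noindent $(c)$ We use two patching theorems.

\smallskip

(P1) \cite[Cor. 4.5]{GP} Let $\gX$ be a model with closed fiber $Y$, and let $F_P$ be the fraction field of $\widehat\cO_{\gX,P}$. If $Z(F_P)\neq\emptyset$ for all $P\in Y$, then $Z(F)\neq\emptyset$.

\smallskip

(P2) \cite[\S 3]{Me} Let $U$ be a compact, connected, normal $K$--analytic curve and let $\Mer$ be its sheaf of meromorphic functions. Let a connected rational linear $\Mer(U)$--group act on a $\Mer(U)$--variety, transitively on points over every overfield. If the variety has a point over each stalk $\Mer_x$, it has a point over $\Mer(U)$.

\section{Around tame ramification}

\subsection{Equivariant models}
The next lemma is a form of the known dictionary between parahoric and equivariant group schemes \cite{BS}. We need it for integers $n$ that may be divisible by $p$. The norm in the proof is that of \cite{RTW}.

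\begin{slemma}\label{lem_model}
Let $\cO$ be a complete discrete valuation ring with fraction field $L$ and uniformizer $\pi$. Let $G$ be an adjoint $L$--group split by a finite tamely ramified Galois extension $L_1$. Let $n$ be sufficiently divisible and put $w=\pi^{1/n}$. Then $G_{L(w)}$ extends to a semisimple $\cO[w]$--group scheme whose algebra is a graded subalgebra of the $\ZZ/n$--graded algebra $\bigoplus_{0\leq i<n}L[G]\,w^i$.
\end{slemma}

\begin{proof}
The Galois group of $L_1/L$ fixes a point in the building of the split group $G_{L_1}$. Hence it fixes the barycenter $z$ of a facet. Write $z=z_0+\lambda/r$, where $z_0$ corresponds to a Chevalley model $\gG_0$, $\lambda$ is a cocharacter of $\gG_0$ and $r\geq1$.

Over an algebraic closure $\overline L$, the point $z$ defines a Chevalley model $\gG_z$. It is the conjugate of $\gG_0$ by $\lambda(c)$ for a suitable $c\in\overline L^\times$. Its algebra is the unit ball of a norm on $\overline L[G]$, and this norm is invariant under $\Aut(\overline L/L)$ because $z$ is.

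The algebra of $\gG_0$ is the direct sum of its weight spaces for conjugation by $\lambda$, and $\lambda(c)$ rescales each of them. So our norm comes by extension of scalars from a Galois invariant norm on $L_1[G]$. As $L_1/L$ is tame, this norm comes in turn from $L[G]$: apply Hilbert 90 to the associated graded space, and lift invariants by means of an integer of $L_1$ of trace $1$.

For $n$ sufficiently divisible, the nonzero values of the norm on $L[G]$ lie in $|w|^{\ZZ}$. The unit ball $A$ of $L[G]\otimes_L L(w)$ is graded. Taking orthonormal bases of finite dimensional subspaces, we see that $A\otimes_{\cO[w]}\cO_{\overline L}$ is the algebra of $\gG_z$. We conclude by faithfully flat descent.
\end{proof}

\subsection{Locally tame groups}
The proof in \cite{GP} starts from a global reduction to a finite group of order prime to $p$ and then uses loop group schemes \cite{Gi}. The local information turns out to be enough.

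\begin{stheorem}\label{thm_tame}
Assume that $G_{ad}$ splits over a tamely ramified extension of $F_v$ for every divisorial $v$. If $Z$ is locally soluble, then $Z(F)\neq\emptyset$.
\end{stheorem}

\begin{proof}
We may take $G$ adjoint. By Lipman's resolution, there are a model $\gX$ and a strict normal crossing divisor $D$ containing the closed fiber, such that $G$ extends to a semisimple group scheme over $\gX\setminus D$. By (P1) it suffices to find an $F_P$--point of $Z$ for each closed point $P$.

Choose regular parameters $\pi_1,\pi_2$ of $\cO_{\gX,P}$ such that $\pi_1\pi_2$ vanishes on $D$ near $P$. Put $R=\widehat\cO_{\gX,P}$. Let $\cO_i$ be the completion of $R_{(\pi_i)}$, with fraction field $L_i$. The field $L_i$ contains a divisorial completion of $F$. Thus $Z(L_i)\neq\emptyset$, and Lemma \ref{lem_model} applies to $G_{L_i}$. We take the same $n$ for $i=1,2$.

The ring $R'=R[w_1,w_2]$, where $w_i^n=\pi_i$, is a complete regular local ring with parameters $w_1,w_2$. Its $(\ZZ/n)^2$--grading defines an action of $\mu=\mu_n\times\mu_n$, which makes it a $\mu$--torsor over $R[1/\pi_1\pi_2]$. The completion of $R'_{(w_i)}$ is $\cO_i'=\cO_i\otimes_RR'$.

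We glue $G$ over $R'[1/w_1w_2]$ with the pullbacks to $\cO'_1$ and $\cO'_2$ of the models of Lemma \ref{lem_model}. This gives a semisimple group scheme over the punctured spectrum of $R'$. Its Dynkin scheme extends to $R'$ by purity of the branch locus, and hence so does its quasi-split inner form. Torsors under reductive group schemes over a regular surface extend across closed points \cite[Th. 6.13]{CTS}. So our group scheme extends to a semisimple $R'$--group scheme $\gG$.

Since $\gG$ is normal and flat over $R'$, its algebra consists of the functions on $G_{R'[1/w_1w_2]}$ that are regular on both local models. It is therefore graded. In other words $\gG$ is $\mu$--equivariant, and so is the smooth projective $R'$--scheme $\gZ$ of parabolic subgroups extending $Z$.

A point of $Z(L_1)$ extends by properness to a section of $\gZ$ over $\cO_1'$. Its reduction modulo $w_1$ extends by properness to the discrete valuation ring $R'/w_1$. Both sections are equivariant, since they are so generically and $\mu$ is flat.

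Given an equivariant section over $R'/w_1^j$, its liftings to $R'/w_1^{j+1}$ form a torsor under a $\mu$--module. As $\mu$ is diagonalizable, the first cohomology group of that module vanishes, so some lifting is equivariant. In the limit we get an equivariant section over $R'$. It descends to $R[1/\pi_1\pi_2]$, whence $Z(F_P)\neq\emptyset$.
\end{proof}

Taking the variety of Borel subgroups, we obtain the following.

\begin{scorollary}\label{cor_split}
A semisimple $F$--group of inner type which splits over every divisorial completion is split. In particular, a central simple $F$--algebra which splits over every divisorial completion is split.
\end{scorollary}

\section{Reduction theory for classical groups}

\subsection{Heights}
For a closed point $a$ of $X$ we put $\deg a=[K(a):K]$. If $g$ is a vector or a matrix over $F_a$, then $v_a(g)$ is the least valuation of its entries. The \emph{height} of an adelic point $g=(g_a)$ of a closed $F$--subgroup of $\GL_m$ is
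\[
\hgt(g)=\sum_a \deg(a)\,\max\bigl(0,-v_a(g_a),-v_a(g_a^{-1})\bigr).
\]
It is subadditive, and homomorphisms of $F$--groups preserve sets of bounded height.

Let $H$ be an adjoint absolutely simple $F$--group with simply connected cover $H^{sc}$. We fix a basis of $\Lie(H)$ and view automorphisms of $H$ as matrices. We fix a closed point $\infty$ such that $H$ has a semisimple model over $\widehat\cO_\infty$ whose Lie algebra is spanned by this basis. Points over $F_\infty$ are viewed as adelic points with all other components equal to $1$.

\begin{sproposition}\label{prop_red}
Assume that $H$ is classical and anisotropic over $F$. There is a constant $c$ such that, for every $\gamma\in H^{sc}(F_\infty)$, some $g\in\Aut(H)(F)$ satisfies $\hgt(g\gamma^{-1})\leq c$.
\end{sproposition}

The proof rests on a small zero lemma in the spirit of Cassels \cite{Ca} and Harder \cite{Ha}.

\subsection{Lagrangian subspaces}\label{subsec_lag}
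Let $D$ be a finite dimensional division $F$--algebra with an involution $d\mapsto\bar d$ whose field of invariant central elements is $F$. Let $\epsilon=\pm1$, and let $\Lambda$ be one of the $F$--subspaces $\{d-\epsilon\bar d\}$ and $\{d\mid \bar d=-\epsilon d\}$. A \emph{space} is a finite dimensional right $D$--vector space equipped with maps
\[
h(u,v)=b(u,v)+\epsilon\,\overline{b(v,u)},\qquad q(v)=b(v,v) \bmod \Lambda,
\]
coming from some sesquilinear form $b$ \cite[Ch. I]{Kn}. A subspace $L$ is \emph{singular} if $h$ and $q$ vanish on it, and \emph{Lagrangian} if moreover $L=L^\perp$. A classical adjoint group that is not of inner type $A$ is the adjoint group of the connected isometry group of a space. Here $h$ is nondegenerate, except in type $B$ in characteristic $2$ \cite[\S 26]{KMRT}, \cite{Ti1}.

Choose a sheaf $\cD$ of maximal $\cO_X$--orders in $D$. A \emph{lattice} is a vector bundle on $X$ with a right action of $\cD$. Lattices are locally free over $\cD$ \cite[\S 18]{Re}. We write $\mathrm{sl}(\cN)=\deg(\cN)/\mathrm{rank}_{\cO_X}(\cN)$ for the slope.

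Let $\cN^*$ be the lattice of semilinear maps from $\cN$ to $\overline\cD\cD$. This is an exact duality. Comparing it with the $\cO_X$--dual, by means of a nonzero linear form $D\to F$, we get a constant $c_0$ with
\begin{equation}\label{eq_dual}
\mathrm{sl}(\cN^*)\geq-\mathrm{sl}(\cN)-c_0 .
\end{equation}
A lattice $\cM$ in a space is \emph{unimodular} if $h$ identifies $\cM$ with $\cM^*$ and if, over each completed local ring, $b$ can be chosen with values in $\overline\cD\cD$ on $\cM$. A hyperbolic space contains unimodular lattices, for instance those of the form $\cN\oplus\cN^*$.

\begin{slemma}\label{lem_lag}
Let $M$ be a hyperbolic space. There is a constant $c$ such that, for every unimodular lattice $\cM$ in $M$, some Lagrangian $L$ satisfies $\deg(L\cap\cM)\geq-c$.
\end{slemma}

\begin{proof}
Choose a Lagrangian $L$ for which $\cL=L\cap\cM$ has maximal degree. Choose a nonzero quotient lattice $\cQ=\cL/\cL_1$ of minimal slope, say $-\nu$. Then $\mathrm{sl}(\cL)\geq-\nu$, and every nonzero sublattice of $\cQ$ has slope at most $-\nu$. We must bound $\nu$ from above. The terms $O(1)$ below do not depend on $\cM$.

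The lattice $\cM_1=\cL_1^\perp/\cL_1$ is unimodular, and we have an exact sequence
\[
0\to\cQ\to\cM_1\to\cQ^*\to0 .
\]
It has sections with Lagrangian image over each completed local ring. Indeed, any section $s$ can be corrected by the map $\cQ^*\to\cQ$ given by the form $b(s\,\cdot,s\,\cdot)$.

Let $Q$ be the generic fiber of $\cQ$. Over $F$, the sections with Lagrangian image form an affine space under an $F$--subspace $N\subset\mathrm{Hom}_D(Q^*,Q)$. Put $n=\dim_FN$; it is bounded in terms of $M$. Let $\cE$ be the sheaf of those maps $\cQ^*\to\cM_1$ which lie in the $F$--span of this affine space. Composing with the projection to $\cQ^*$ gives an exact sequence of vector bundles
\[
0\to\cN\to\cE\to\cO_X\to0,\qquad \cN=N\cap\mathcal{H}om_\cD(\cQ^*,\cQ).
\]

The $F$--group $\GL_D(Q)$ acts on $N$, a scalar of $F$ acting by its square. Its group of $F$--characters is infinite cyclic. Hence $(\det_N)^{\dim_FQ}=(\det_Q)^{2n}$. Since $\cQ$ is the transform of a free lattice by an adelic point of $\GL_D(Q)$, we get $\deg\cN=-2n\nu+O(1)$. By Riemann--Roch, $\cE(A)$ has a nonzero section $s$ for some divisor $A$ with
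\[
\deg A=\frac{2n}{n+1}\,\nu+O(1).
\]
For $\nu$ larger than a constant, this implies
\begin{equation}\label{eq_gain}
\nu-c_0-\deg A>-\nu .
\end{equation}

Assume that \eqref{eq_gain} holds. The image of $s:\cQ^*(-A)\to\cM_1$ is isomorphic to $\cQ_1^*(-A)$ for a nonzero sublattice $\cQ_1\subset\cQ$. By \eqref{eq_dual} and \eqref{eq_gain} its slope is greater than $-\nu$, so it does not lie in $\cQ$. Therefore $s$ is a nonzero multiple of a section with Lagrangian image. The preimage of this image in $\cL_1^\perp$ spans a Lagrangian of $M$, and its degree is greater than $\deg\cL_1+\deg\cQ=\deg\cL$. This contradicts the choice of $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_red}]
Suppose first that $H^{sc}=\SL_1(D)$ for a central division $F$--algebra $D$, with a sheaf of orders $\cD$. The vector bundle $\cD\gamma$ has the same degree as $\cD$. So there is a divisor $A$, independent of $\gamma$, such that $(\cD\gamma)(A)$ has a nonzero section $g\in D^\times$. The adele $g\gamma^{-1}$ has poles bounded by $A$. Its reduced norm is a rational function with boundedly many poles, hence with boundedly many zeros. Thus $g\gamma^{-1}$ has bounded height in $\GL_1(D)$, and so does its image in $H$.

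In the other cases $H$ comes from a space $V$, which has no nonzero singular subspace because $H$ is anisotropic. We view $\gamma$ as an isometry. Isometries have $F$--determinant $\pm1$. Let $\cV$ be the trivial vector bundle spanned by an $F$--basis of $V$.

Assume that $h$ is nondegenerate. Then $M=V\perp(-V)$ is hyperbolic. Fix a unimodular lattice $\cM_0$ in $M$ and apply Lemma \ref{lem_lag} to $(\gamma^{-1},1)\cM_0$. As $\cM_0$ lies between two fixed twists of $\cV\oplus\cV$, we obtain a singular subspace $L\subset M$ with
\begin{equation}\label{eq_L}
\dim L=\dim V,\qquad \deg\bigl(L\cap(\gamma^{-1}\cV\oplus\cV)\bigr)\geq-c_1 ,
\end{equation}
where $c_1$ does not depend on $\gamma$. Since $L$ meets both summands trivially, it is the graph of an isometry $g$ of $V$. By \eqref{eq_L}, the quotient of $\gamma^{-1}\cV$ by $\gamma^{-1}\cV\cap g^{-1}\cV$ has $K$--dimension at most $c_1$. So $g\gamma^{-1}\cV\subset\cV(A)$ for an effective divisor $A$ of degree at most $c_1$. The determinant being $\pm1$, the height of $g\gamma^{-1}$ is bounded.

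It remains to obtain \eqref{eq_L} in type $B_r$ in characteristic $2$. The radical of $h$ is then a line $Fe$, and $\gamma$ fixes $e$. The quotient $M'=(V\perp -V)/F(e,e)$ is a regular quadratic space of dimension $4r+1$ and Witt index $2r$. It is therefore a hyperplane in a hyperbolic space $M$. By Witt's theorem $(\gamma^{-1},1)$ extends to an isometry $\gamma'$ of $M\otimes F_\infty$.

Apply Lemma \ref{lem_lag} to $\cM=\gamma'\cM_0$, with $\cM_0$ a fixed unimodular lattice. Intersect the Lagrangian with $M'$ and take the preimage $L$ in $V\perp -V$. The degrees of the line bundles $\cM/(\cM\cap M')$ and $F(e,e)\cap(\gamma^{-1}\cV\oplus\cV)$ do not depend on $\gamma$. So \eqref{eq_L} holds, and we conclude as before.
\end{proof}

\subsection{Contracting elements}
For a field $E\supset F$, call a nonzero vector of $\Lie(H)\otimes E$ \emph{unstable} if it lies in the Lie algebra of the unipotent radical of a parabolic $E$--subgroup.

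\begin{scorollary}\label{cor_contract}
Let $H$ be classical and anisotropic. There is a subset $\Sigma=\Sigma^{-1}$ of $\Aut(H)(F)$ of bounded height such that, for every unstable $\xi\in\Lie(H)\otimes F_\infty$, some $g\in\Sigma$ satisfies
\[
\deg(\infty)\bigl(v_\infty(g\xi)-v_\infty(\xi)\bigr)+\sum_{a\neq\infty}\deg(a)\,v_a(g)\geq1 .
\]
\end{scorollary}

\begin{proof}
Take $c$ as in Proposition \ref{prop_red} and fix an integer $l\geq c+1$. A parabolic subgroup showing that $\xi$ is unstable extends to $\widehat\cO_\infty$ and has a Levi subgroup there. The sum of the coroots of its unipotent radical is a cocharacter $\lambda$ of $H^{sc}$ defined over $\widehat\cO_\infty$. The weights of $\lambda$ on $\Lie(H)$ are bounded in terms of the root system, and they are positive on the radical.

Let $\pi$ be a uniformizer at $\infty$ and put $\gamma=\lambda(\pi^l)$. Then $\hgt(\gamma)$ is bounded independently of $\xi$, and $v_\infty(\gamma\xi)\geq v_\infty(\xi)+l$. Choose $g$ with $\hgt(g\gamma^{-1})\leq c$. Then $\hgt(g)$ is bounded independently of $\xi$, and the displayed sum is at least $l\deg(\infty)-c\geq1$.
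\end{proof}

\section{A Euclidean algorithm on the analytic curve}

\subsection{Functions of bounded degree}
The Berkovich curve $X^\an$ is compact. Its points are the closed points of $X$ and the absolute values of $F$ extending that of $K$. For such an absolute value $x$, the completion of $F$ is denoted by $\cH(x)$. The set of points of $X^\an$ having a given closed point of a model as center is open. The \emph{degree} of $f\in F$ is the degree of its divisor of poles.

\begin{slemma}\label{lem_degree}
Let $x$ be an absolute value in $X^\an$ and let $d\geq0$. There is a model whose local ring $\cO_P$ at the center of $x$ contains every $f\in F$ of degree at most $d$ with $|f|_x\leq1$.
\end{slemma}

\begin{proof}
By Riemann--Roch, all functions of degree at most $d$ are quotients of two elements of a fixed finite dimensional $K$--subspace $W\subset F$. Since $K$ is complete and discretely valued, $W$ has a basis $(e_i)$ which is orthogonal for $|\cdot|_x$.

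The elements $ce_i/e_j$ with $c\in K$ and $|ce_i/e_j|_x\leq1$ span a finitely generated $T$--module. Choose a model such that $\cO_P$ contains this module. Let $\varphi=\sum c_ie_i$ be a nonzero element of $W$ with largest term $c_je_j$. Then $\varphi/c_je_j$ lies in $\cO_P$ and has absolute value $1$, so it is a unit. Thus every nonzero $f$ as in the statement is a unit times some $ce_i/e_j$ of absolute value at most $1$.
\end{proof}

\begin{slemma}\label{lem_shirshov}
Let $\Sigma=\Sigma^{-1}\subset\GL_m(F)$ have bounded height, and assume that the group $\Gamma$ generated by $\Sigma$ is bounded for $|\cdot|_x$. There are a model and an integer $N\geq 0$ such that $t^N\Gamma\subset M_m(\cO_P)$, where $P$ is the center of $x$.
\end{slemma}

\begin{proof}
We use Shirshov's theorem \cite[\S 4.2]{Ro}. It concerns an algebra over a commutative ring which is generated by finitely many elements and satisfies a monic polynomial identity of degree $e$. If all words of length at most $e$ in the generators are integral, then the algebra is a finite module. Subrings of $M_m(F)$ satisfy the standard identity of degree $2m$.

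The characteristic polynomials of the elements of $\Gamma$ have coefficients of absolute value at most $1$. For words of length at most $2m$ in $\Sigma$, these coefficients have bounded degree. By Lemma \ref{lem_degree} we can choose the model so that they all lie in $\cO_P$, and so that $t^{N_0}\Sigma\subset M_m(\cO_P)$ for some $N_0$.

As $\cO_P$ is noetherian, the $\cO_P$--span of $\Sigma$ is spanned by finitely many elements of $\Sigma$. By Shirshov's theorem, $\cO_P[\Gamma]$ is a finite $\cO_P$--module. It is contained in $M_m(\cO_P[1/t])$, and the lemma follows.
\end{proof}

\subsection{Classical groups}

\begin{stheorem}\label{thm_classical}
Let $G$ be absolutely simple and classical. If $Z=\Par_I(G)$ is locally soluble, then $Z(F)\neq\emptyset$.
\end{stheorem}

\begin{proof}
\emph{Step 1: the bad locus.}
Let $S$ be the set of $x\in X^\an$ with $Z(\Mer_x)=\emptyset$. It is closed, hence compact. The field $\Mer_x$ lies between the henselization and the completion of $F$ at $x$ \cite[\S 2]{Be}. A smooth variety has a point over the henselization as soon as it has one over the completion. Thus $S$ is the set of absolute values $x$ with $Z(\cH(x))=\emptyset$. By assumption none of them is divisorial, so their centers on every model are closed points.

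Theorem (P2) applies to $Z$. Indeed the group $\GL_1(A)$ in inner type $A$, and the connected isometry group otherwise, acts transitively on points by the Borel--Tits conjugacy theorem. These groups are rational in all characteristics: the Cayley relation $h(u,v)=b(u,v-gv)$ is a birational correspondence between a component of the isometry group and the affine space of forms $b$ defining $(h,q)$.

It is therefore enough to show that $S$ is empty. We assume the contrary.

\smallskip

\emph{Step 2: reduction to a group which is anisotropic on all of $S$.}
Consider all finite separable extensions $F'/F$ and all points $x$ in the bad locus of $Z_{F'}$. Choose a pair for which the rank $r$ of $G_{\cH(x)}$ is maximal. After enlarging $F'$ inside its henselization at $x$, the group $G_{F'}$ has rank $r$. We replace $F$ by $F'$. By maximality, the semisimple anisotropic kernel of $G$ now remains anisotropic at every point of $S$.

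Since $Z(F)=\emptyset$, the adjoint group of this kernel has a factor $R_{F_1/F}(H)$ whose diagram is not contained in $I$. Here $H$ is absolutely simple and classical, and the trace of $I$ defines a variety $Z_H$ of proper parabolic subgroups of $H$. Whenever $Z(E)\neq\emptyset$, we have $\Delta_0(G_E)\subset I\cap\Delta_0(G)$, and so $Z_H(E\otimes_FF_1)\neq\emptyset$. Hence $Z_H$ is locally soluble and its bad locus is the preimage of $S$.

We replace $(F,G,Z)$ by $(F_1,H,Z_H)$. Then $S\neq\emptyset$, and $H$ is anisotropic over $\cH(x)$ for every $x\in S$. Let $\infty$ and $\Sigma$ be as in Corollary \ref{cor_contract}, and let $\Gamma\subset\GL_m(F)$ be generated by $\Sigma$. An anisotropic reductive group over a complete nonarchimedean field has a bounded group of points \cite{Pr}. So $\Gamma$ is bounded at each point of $S$.

\smallskip

\emph{Step 3: two models.}
By compactness, the centers of the points of $S$ on any model form a finite set. By compactness and Lemma \ref{lem_shirshov}, there are an integer $N$ and a model $\gX$, with set of centers $\cP$, such that
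\begin{equation}\label{eq_bounded}
t^N\Gamma\subset M_m(\cO_{\gX,P})\qquad\text{for all }P\in\cP .
\end{equation}
By Lemma \ref{lem_degree} we can also arrange that each of these local rings contains a function with a pole at $\infty$. Then $\infty$ does not specialize into $\cP$.

For $P\in\cP$, choose $s$ in the maximal ideal of $\cO_{\gX,P}$ vanishing on no component of the closed fiber. For $e$ large, we have $|s^e|_x<|t|$ at all $x\in S$ with center $P$. We blow up the ideals $(s^e,t)$, each supported at its point $P$, and resolve singularities. This gives a model $\gX'\to\gX$ which is an isomorphism outside $\cP$.

Let $Y'$ be the closed fiber of $\gX'$ and let $\cP'$ be the set of centers of $S$ on $\gX'$. Call a component of $Y'$ \emph{old} if it is not contracted in $\gX$. No old component meets $\cP'$. Indeed $s^e/t$ is regular at the points of $\cP'$ above $P$, while it has a pole along each old component whose image contains $P$.

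Let $\mathfrak U$ be the formal completion of $\gX'$ along $Y'\setminus\cP'$. Its generic fiber $U$ is a compact analytic domain of $X^\an$ which contains $\infty$ and avoids $S$. By (P2), $Z$ has a meromorphic point on each connected component of $U$. So there is a meromorphic section $\xi$ of $\Lie(H)$ on $U$ which is unstable on each component.

For $g\in\Gamma$ we put
\[
\delta(g)=\sum_{a\in U}\deg(a)\bigl(v_a(g\xi)-v_a(\xi)\bigr),
\]
where $a$ runs over the closed points of $X$ lying in $U$. The sum is finite.

\smallskip

\emph{Step 4: $\delta$ is bounded above.}
The coordinates of $g\xi$ are meromorphic functions on the regular formal scheme $\mathfrak U$. Consider the divisor
\[
D_g=\sum_{a\in U}v_a(g\xi)\,\overline{\{a\}}+\sum_{C}v_C(g\xi)\,C
\]
on $\gX'$, where $C$ runs over the components of $Y'$. Then $g\xi$ is a section of $\cO(-D_g)^m$ on $\mathfrak U$ which vanishes identically on no component. An old component $C$ is a projective curve contained in $\mathfrak U$, so $D_g\cdot C\leq0$. Let $Y_0$ be the part of $\dv(t)$ supported on the old components. Then
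\begin{equation}\label{eq_neg}
D_g\cdot Y_0\leq0 .
\end{equation}

We compute $(D_g-D_1)\cdot Y_0$ term by term.
\begin{itemize}
\item If $a$ specializes into $\cP$, then $g\in\GL_m(\cO_{X,a})$ by \eqref{eq_bounded}, and $v_a(g\xi)=v_a(\xi)$.
\item For the other points $a$, we have $\overline{\{a\}}\cdot Y_0=\overline{\{a\}}\cdot\dv(t)=\deg a$.
\item If the image of $C$ in $\gX$ avoids $\cP$, then $C\cdot Y_0=C\cdot\dv(t)=0$.
\item If the image of $C$ contains some $P\in\cP$, then $v_C\geq0$ on $\cO_{\gX,P}$. Applying \eqref{eq_bounded} to $g$ and $g^{-1}$ gives $|v_C(g\xi)-v_C(\xi)|\leq Nv_C(t)$.
\end{itemize}
Hence $(D_g-D_1)\cdot Y_0-\delta(g)$ is bounded independently of $g$. By \eqref{eq_neg}, $\delta$ is bounded above on $\Gamma$.

\smallskip

\emph{Step 5: $\delta$ is not bounded above.}
Let $g\in\Gamma$. The expansion of $g\xi$ at $\infty$ is an unstable vector. Let $g'\in\Sigma$ be attached to it by Corollary \ref{cor_contract}. For $a\in U$ we have $v_a(g'g\xi)-v_a(g\xi)\geq v_a(g')$, and for $a\notin U$ we have $v_a(g')=0$ by \eqref{eq_bounded}. Therefore $\delta(g'g)\geq\delta(g)+1$. Iterating, we contradict Step 4.
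\end{proof}

\section{Local-global principle for exceptional groups}

\subsection{Borel subgroups}

\begin{sproposition}\label{prop_borel}
An absolutely simple $F$--group $G$ which is quasi-split over every divisorial completion is quasi-split.
\end{sproposition}

\begin{proof}
By Corollary \ref{cor_split} and Theorem \ref{thm_classical}, we may assume that $G$ is trialitarian or of type $^2E_6$. Let $G_1$ be the simply connected quasi-split group of the same inner class. Let $G'$ be split simply connected, of type $F_4$ in the first case and $E_7$ in the second.

\begin{sclaim}
There is an embedding $G_1\to G'$ such that every class in the kernel of $H^1(F,G_1)\to H^1(F,G')$ twists $G_1$ into a quasi-split group.
\end{sclaim}

Put $O=F$ in characteristic $0$, and otherwise let $O$ be a Cohen ring with residue field $F$. Lift the cubic or quadratic algebra defining the star action to an \'etale $O$--algebra $L$.

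In the cubic case, embed $L$ in $M_3(O)$, hence in the split Albert algebra, and take the subgroup of $G'_O$ fixing $L$ pointwise. In the quadratic case, use the homomorphism $\SL_2\to G'_O$ given by three strongly orthogonal roots whose coroots add up to $2\omega_7^\vee$. Embed the norm one torus of $L$ in $\SL_2$ and take the derived group of its centralizer in $G'_O$.

We obtain a simply connected $O$--group scheme of type $D_4$ or $E_6$, with star action given by $L$. Its generic fiber contains a split $\SL_3$, resp. a split $F_4$, and so is quasi-split. Thus this group scheme lifts $G_1$.

The embedding has Rost multiplier $1$, as it is geometrically generated by long root subgroups. In characteristic $0$, the Rost invariant has trivial kernel for quasi-split simply connected groups of type $D_4$ and $E_6$ \cite{Ga}. Now lift a class of the kernel to $O$. Its image in $H^1(O,G')$ is trivial by Hensel's lemma, so the class is trivial over the fraction field of $O$. Since the scheme of Borel subgroups is proper, the Claim follows.

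\smallskip

Let $B_1$ be a Borel subgroup of $G_1$, with maximal torus $T_1$, and let $C$ be the center of $G_1$. The tori $T_1$ and $T_1/C$ are quasi-trivial. Hence $H^2(F,C)$ injects into $H^2(F,T_1)$, a product of Brauer groups of finite extensions of $F$. The Tits class of $G$ is locally trivial, so it is trivial by Corollary \ref{cor_split}. Thus $G^{sc}$ is the twist of $G_1$ by some $\eta\in H^1(F,G_1)$.

Over each $F_v$ the class $\eta$ comes from $C$, hence from $T_1$, and so is trivial. By Corollary \ref{cor_split}, the twist of $G'$ by $\eta$ is split. The image of $\eta$ in $H^1(F,G')$ then comes from the center of $G'$, and is trivial for the same reason. The Claim shows that $G$ is quasi-split.
\end{proof}

\subsection{Albert algebras}
For the standard facts used here, which hold in all characteristics, we refer to \cite{GPR} and \cite{Ti1}.

\begin{sproposition}\label{prop_albert}
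Let $Z=\Par_I(G)$ be locally soluble. Assume that $G$ has type $F_4$ and $I=\{1,2,3\}$, or that $G$ has type $^1E_6$ and $I$ is a proper subset containing $\{2,3,4,5\}$. Then $Z(F)\neq\emptyset$.
\end{sproposition}

\begin{proof}
We first show that an Albert $F$--algebra $J$ which is reduced over every $F_v$ is reduced. Over an extension $F'$ of degree at most $2$, it is a first Tits construction. A reduced first Tits construction is split, so $J_{F'}$ is split by Corollary \ref{cor_split}. The cubic norm of $J$ has a nontrivial zero over $F'$, hence over $F$, and $J$ is reduced.

In type $^1E_6$, the Tits algebra of $G$ splits over every $F_v$, hence over $F$. So $G^{sc}$ is the isometry group of the norm of an Albert algebra $J$. The variety $Z$ has a point over a field exactly when $J$ becomes reduced, and we are done.

In type $F_4$, we have $G=\Aut(J)$, and $Z$ is the variety of lines spanned by elements of rank one and trace zero. Thus $J$ is locally reduced, and so $J=H_3(C,\langle a_1,a_2,a_3\rangle)$ for an octonion algebra $C$ with norm $n_C$. The variety $Z$ has a point over a field exactly when $\langle a_1,a_2,a_3\rangle\otimes n_C$ becomes isotropic. We apply Theorem \ref{thm_classical} to this quadric.
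\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm_list}]
We may assume that $I$ is a proper subset and is not one of the stated exceptions. By Theorem \ref{thm_classical} we may assume that $G$ is not classical. If $p=0$, Theorem \ref{thm_tame} applies, so let $p>0$.

By Tits' tables \cite{Ti1}, an isotropic group of type $G_2$ is split. For the other exceptional types, the nonempty proper diagrams $\Delta_0$ are as follows (we omit braces and commas).
\[
\begin{array}{c|l}
{}^{3}D_4,\ {}^{6}D_4 & 134\\
F_4 & 123\\
{}^1E_6 & 2345,\quad 1356\\
{}^2E_6 & 345,\quad 2345,\quad 1356,\quad 13456\\
E_7 & 257,\quad 2345,\quad 23457,\quad 123457,\quad 234567,\quad 123456\\
E_8 & 2345,\quad 234567,\quad 2345678,\quad 123456,\quad 1234567
\end{array}
\]

Suppose first that $G$ is trialitarian and $p\leq3$, or that $G$ has type $^2E_6$ and $p=2$. In type $D_4$ we have $I\subset\{2\}$, and $\{2\}$ is not the anisotropic kernel of any form of $D_4$. In type $E_6$ the set $I$ contains none of the diagrams listed above. So $G$ is quasi-split over every $F_v$, and Proposition \ref{prop_borel} applies.

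In the remaining cases the star action has order prime to $p$. Let $v$ be divisorial and let $E$ be the maximal tamely ramified extension of $F_v$. Its absolute Galois group is a pro-$p$ group, possibly trivial. So $G_E$ has inner type, and $\Delta_0(G_E)\subset I$.

Over such a field, an anisotropic absolutely simple group of inner type can exist only if $p$ is a torsion prime of its type \cite{Ti2}, \cite[\S 2]{Se}. This means $p\mid n+1$ for $A_n$, $p=2$ for $B_n$ and $D_n$, and $p\leq3$ for $E_6$ and $E_7$. We apply this to the factors of the anisotropic kernel of $G_E$. The list shows that $\Delta_0(G_E)$ is empty, except in the following situations.
\begin{itemize}
\item $p=3$, and $I$ contains $1356$ in type $E_6$, or $123456$ in type $E_7$ or $E_8$.
\item $p=2$, and $I$ contains $257$ in type $E_7$, or $2345$ in type $E_7$ or $E_8$.
\item $p=2$, and $I$ contains $123$ in type $F_4$, or $2345$ in type $^1E_6$.
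\end{itemize}
The first two are excluded by assumption, and the third is Proposition \ref{prop_albert}. Otherwise $G_E$ is split for every $v$, and we conclude by Theorem \ref{thm_tame}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Case (d) is Theorem \ref{thm_tame}. For the other cases, write $G_{ad}=\prod_jR_{F_j/F}(G_j)$ with $G_j$ absolutely simple. Then $Z=\prod_jR_{F_j/F}(Z_j)$, where each $Z_j$ is a locally soluble twisted flag variety of $G_j$ over $F_j$. Under (a), (b) or (c), no $Z_j$ is among the exceptions of Theorem \ref{thm_list}.
\end{proof}

\begin{sremarks}
(a) For every $G$ and every $p>0$, a locally soluble $Z$ has a zero-cycle whose degree is a power of $p$. Indeed, take a finite Galois extension splitting $G$ and a prime $\ell\neq p$. Theorem \ref{thm_tame} applies over the fixed field of a Sylow $\ell$--subgroup, whose degree is prime to $\ell$.

\smallskip

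\noindent (b) Apart from the rationality needed in (P2), section 4 uses the type of the group only through Proposition \ref{prop_red}. We do not know whether that proposition holds for the groups in the table of Theorem \ref{thm_list}.
\end{sremarks}

\end{document}
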